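\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\GS}{\langle\Delta_\xi,\Delta_\xi\rangle}

\begin{document}

\title[A uniform height gap for Gross--Schoen cycles]{A uniform height gap for Gross--Schoen cycles and normal functions over complex function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gross--Schoen height of a curve of genus $g$ over a complex function field is at least a positive constant $c(g)$, unless the Abel--Jacobi class of the cycle is locally constant modulo an abelian scheme. The constant does not depend on the base curve, and no closed subset of the moduli space is excluded. The same holds for every admissible normal function. For curves with full symplectic monodromy and non-torsion Ceresa class, the height is at least a fixed multiple of the Faltings height. For such curves the slope inequalities of Moriwaki and Zhang improve by a factor greater than one.
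\end{abstract}

\maketitle

\section{Introduction}

Zhang \cite{Zh} wrote the admissible self-intersection of the dualizing sheaf of a curve as a sum of two terms. One comes from the reduction graphs, and the other is the height of the Gross--Schoen cycle. Cinkir \cite{Ci} proved that the first term is either zero or bounded below in terms of the genus alone. We study the same question for the second term over a complex function field. We prove a height gap for admissible normal functions, with the following applications.

$(i)$ The Gross--Schoen height is bounded below in terms of the genus, except when it reduces to a N\'eron--Tate height.

$(ii)$ For curves with full monodromy we obtain an inequality of Lang--Silverman type that is uniform in the base curve. It strengthens the slope inequality and shows that the heights of these curves form a discrete set.

These results fall short of the main problem left open in \cite{Ci}, which is the sign of the Gross--Schoen height over number fields and in positive characteristic. We prove nothing about that problem. Our constants are not effective, and we do not settle the N\'eron--Tate case excluded in $(i)$.

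All varieties are defined over $\CC$. The tools are mixed Hodge theory and multiplier ideals, and the results that we borrow are stated where they are used.

\section{The Gross--Schoen height, the slope inequality and main results}\label{sec main}

Let $f:X\to Y$ be a relatively minimal semistable fibration of a smooth projective surface over a smooth projective curve. Let $C$ be its generic fiber, of genus $g\geq3$, and put $\chi_f=\deg f_*\omega_{X/Y}$. Write $\Gamma_y$ for the polarized metrized graph of a singular fiber, and $\ell,\epsilon,\varphi,\lambda$ for the invariants of \cite{Zh,Ci}. They are non-negative, and
\begin{equation}\label{eq lambda}
\lambda=a_g\varphi+\frac{\epsilon+\ell}{12},\qquad a_g=\frac{g-1}{6(2g+1)}.
\end{equation}
Let $\Delta_\xi$ be the canonical Gross--Schoen cycle on $C^3$. Zhang's formula \cite[Corollary 1.3.2]{Zh} and Noether's formula give
\begin{equation}\label{eq Zhang}
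\omega_a^2=\frac{2g-2}{2g+1}\Big(\GS+\sum_y\varphi(\Gamma_y)\Big),\qquad
\chi_f=a_g\GS+\sum_y\lambda(\Gamma_y).
\end{equation}
Let $\delta_i$ be the number of nodes of type $i$ in the fibers. Cinkir \cite{Ci} proved that
\begin{equation}\label{eq Cinkir}
\sum_y\lambda(\Gamma_y)\geq\frac{g}{8g+4}\,\delta_0+\sum_{i\geq1}\frac{i(g-i)}{2g+1}\,\delta_i .
\end{equation}
Together with $\GS\geq0$, this gives Moriwaki's slope inequality \cite{Mo}. By \eqref{eq Zhang} the height $\GS$ is rational. The denominators of the numbers $\lambda(\Gamma_y)$ are unbounded, so rationality alone gives no gap.

Let $H$ be the variation of Hodge structure formed by the first homology of the smooth fibers. The Ceresa cycle defines a normal function $\nu_C$ with values in
$$V_C=(\textstyle\bigwedge^3H)(-1)/H,$$
which has weight $-1$. Any polarized variation $V$ of weight $-1$ splits as $V_\ab\oplus V_\tr$. Here $V_\ab$ is the largest subvariation whose Hodge types are $(-1,0)$ and $(0,-1)$, so that its intermediate Jacobian is an abelian scheme. A normal function is called \emph{flat} if its real Betti coordinates are locally constant (see \S\ref{sec Betti}).

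The closest earlier work is that of Gao and Zhang \cite{GZ1,GZ2}. They computed the rank of the Betti map of a normal function by means of the mixed Ax--Schanuel theorem, and showed that its degeneracy loci are Zariski closed. They deduced a height inequality for the Gross--Schoen cycle on a dense open subset of $M_g$. Hain \cite{Ha2} proved independently that the Ceresa normal function has maximal rank. Our Proposition~\ref{prop leaves} follows the method of Gao and Zhang. What we add is a bound that also holds for curves inside the degeneracy loci, and for arbitrary normal functions.

In \S\ref{sec Betti} we attach a height $h(\nu)\geq0$ to a normal function $\nu$ on a curve. It vanishes exactly when $\nu$ is flat. We also define the \emph{carrier} $W(\nu)\subset V_\tr$, which is the smallest subvariation modulo which $\nu_\tr$ is flat, and its Hodge degree $d(W(\nu))\geq0$.

\begin{theorem}\label{thm general}
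Let $\nu$ be an admissible normal function on a smooth quasi-projective variety $S$, with values in a polarized variation of weight $-1$. There is $c>0$ with the following property. For every smooth connected curve $Y$ and every morphism $y:Y\to S$, either $(y^*\nu)_\tr$ is flat, or
$$h(y^*\nu)\geq c\,\big(1+d(W(y^*\nu))\big).$$
\end{theorem}
\begin{proof}
This follows from Proposition~\ref{prop stratum} by Noetherian induction. Indeed, that proposition cuts $S$ into finitely many locally closed pieces, each with a constant that works for the curves whose generic point maps to that piece.
\end{proof}

\begin{theorem}\label{thm gap}
For each $g\geq3$ there is $c(g)>0$ such that, for every $Y$ and every $f$ as above, either $(\nu_C)_\tr$ is flat or $\GS\geq c(g)$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm general} to the Ceresa normal function on the moduli space of curves with level $3$ structure, and use Lemma~\ref{lem GS}. The curve $C$ acquires such a structure over a cover of $Y$ whose degree is bounded in terms of $g$.
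\end{proof}

We say that $f$ has \emph{full monodromy} if its monodromy group is Zariski dense in $\mathrm{Sp}_{2g}$.

\begin{theorem}\label{thm full}
For each $g\geq3$ there is $c_1(g)>0$ with the following property. If $f$ has full monodromy, then either $\nu_C$ is torsion and $\GS=0$, or
$$\GS\geq c_1(g)\,\chi_f .$$
\end{theorem}
\begin{proof}
The local system $V_C$ is irreducible and has no invariants, also on every finite cover. Its Hodge type $(1,-2)$ is non-zero, so $V_C=(V_C)_\tr$. If $\nu_C$ is flat, then it is torsion by Lemma~\ref{lem flat}, and $\GS=0$ by Lemma~\ref{lem GS}. Otherwise $W(\nu_C)=V_C$. The splitting principle gives
$$d(V_C)=\Big(\binom{2g-2}{2}-1\Big)\chi_f,$$
and we conclude from Theorem~\ref{thm general} as in the preceding proof.
\end{proof}

\begin{corollary}\label{cor slope}
Put $\eta=a_gc_1(g)$. Consider the fibrations of genus $g$, over all base curves, that have full monodromy and non-torsion $\nu_C$.
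\begin{itemize}
\item[$(i)$] Each of them satisfies
$$\chi_f\geq(1+\eta)\sum_y\lambda(\Gamma_y),\qquad
\omega_a^2\geq(1+\eta)\frac{2g-2}{2g+1}\sum_y\varphi(\Gamma_y).$$
\item[$(ii)$] Their heights $\GS$ take only finitely many values below any given bound.
\end{itemize}
\end{corollary}
\begin{proof}
By Theorem~\ref{thm full}, \eqref{eq Zhang} and \eqref{eq lambda},
$$\GS\geq c_1(g)\sum_y\lambda(\Gamma_y)\geq\eta\sum_y\varphi(\Gamma_y).$$
Substituting in \eqref{eq Zhang} gives $(i)$. A bound on $\GS$ bounds the integer $\chi_f$, and then \eqref{eq Cinkir} bounds the total number of nodes. This leaves finitely many collections of graphs, so $(ii)$ follows from \eqref{eq Zhang}.
\end{proof}

\begin{remark}
If $(\nu_C)_\tr$ is flat, then $\GS$ is a N\'eron--Tate height on the abelian scheme attached to $(V_C)_\ab$. This happens for Picard curves \cite{LS}. Lower bounds for N\'eron--Tate heights that depend on the base curve are proved in \cite{LY,GG}. A bound independent of the base would be a form of Lehmer's problem, which our method does not address.
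\end{remark}

\section{Normal functions and their Betti forms}\label{sec Betti}

Let $S$ be smooth, connected and quasi-projective. Our variations have rational coefficients and admit an invariant lattice. Let $V$ be a variation of weight $-1$ on $S$ with polarization $Q$. An admissible normal function $\nu$ is an extension
$$0\to V\to E\to\QQ(0)\to0$$
of admissible variations of mixed Hodge structure. We say that $\nu$ is torsion if the extension splits.

Locally on $S$, choose a flat rational vector $e\in E$ lifting $1$. The map $V_\RR\to V_\CC/F^0$ is bijective, so there is a unique $b(s)\in V_\RR$ with
$$e-b(s)\in F^0E_s.$$
The \emph{Betti map} $b$ is real analytic. Its differential does not depend on $e$, and $\nu$ is \emph{flat} if $db=0$.

Since $F^0E$ is holomorphic and satisfies Griffiths transversality, we have $\bar\partial b\in F^0V$ and $\partial b\in F^{-1}V$. Since $b$ is real, it follows that
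\begin{equation}\label{eq type}
\partial b\in F^{-1}\cap\overline{F^0}=V^{-1,0}.
\end{equation}
The \emph{Betti form} is $\beta_\nu=\pm Q(db,db)$. It is closed, and by \eqref{eq type} it has type $(1,1)$. The associated Hermitian form is a multiple of the squared Hodge norm of $\partial b$, and we choose the sign that makes it semipositive. Its kernel is $\ker db$. It commutes with pull-back and is additive over orthogonal direct sums. When $S$ is a curve we put $h(\nu)=\int_S\beta_\nu$.

Polarized variations form a semisimple category. We let $V_\tr$ be the orthogonal complement of $V_\ab$, and write $\nu=\nu_\ab+\nu_\tr$. The carrier $W(\nu)$ is the smallest subvariation of $V_\tr$ whose real points contain the values of $db_\tr$. The formation of $V_\ab$, $V_\tr$ and $W(\nu)$ commutes with restriction to dense open subsets. It also commutes with finite \'etale covers, because on a Galois cover these subvariations are stable under the Galois group. On restriction to a subvariety, $V_\ab$ may grow.

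The \emph{Griffiths bundle} of a variation $W$ is $\bigotimes_p(\det\mathrm{Gr}^p_FW)^{\otimes p}$. Its Hodge metric has semipositive curvature \cite{Gr}. On a curve, we define $d(W)$ to be the integral of its first Chern form. Thus $d$ is non-negative and additive. If the local monodromy is unipotent, $d(W)$ is the degree of the canonical extension of the Griffiths bundle, and this extension commutes with pull-back \cite{Ko}. Both $h$ and $d$ are multiplied by the degree under a finite cover of the curve.

\begin{lemma}\label{lem flat}
If $V$ has no non-zero monodromy invariants, then a flat normal function is torsion.
\end{lemma}
\begin{proof}
The vector $e-b$ is an invariant lift of $1$ to $E_\RR$. Such a lift is unique and is determined by rational linear equations, so it is rational. It lies in $F^0E$, and so it splits the extension.
\end{proof}

\begin{lemma}\label{lem GS}
There is $\kappa_g>0$, depending only on $g$, such that $h(\nu_C)=\kappa_g\GS$.
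\end{lemma}
\begin{proof}
Hain and Reed \cite{HR} identify the biextension bundle of $\nu_C$ with $(\det f_*\omega_{X/Y})^{\otimes(8g+4)}$ over the smooth locus. The first Chern form of its metric is a fixed positive multiple of the Betti form \cite{Ha1}. By de Jong and Shokrieh \cite{dJS}, the integral of this Chern form is
$$(8g+4)\Big(\chi_f-\sum_y\lambda(\Gamma_y)\Big).$$
Now use \eqref{eq Zhang}.
\end{proof}

For the rest of this section, let $\bar S$ be a smooth projective compactification of $S$ whose boundary $D$ has simple normal crossings. Assume that the local monodromy of $E$ along $D$ is unipotent. We use the following consequence of the work of Pearlstein--Peters and Brosnan--Pearlstein on the biextension bundle.

\begin{theorem}[\cite{PP,BP}]\label{thm BP}
There is a line bundle $L$ on $\bar S$ with a semipositive singular Hermitian metric which is smooth on $S$ and has first Chern form $\kappa\beta_\nu$ there, for some constant $\kappa>0$.
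\end{theorem}

\begin{lemma}\label{lem growth}
Let $\sigma$ be a local equation of $D$. Near each point of $D$, the coefficients of $\beta_\nu$ are $O(|\sigma|^{-2k})$ for some integer $k\geq1$.
\end{lemma}
\begin{proof}
Call a quantity moderate if it is bounded by a power of $|\sigma|^{-1}$. We work on finitely many sectors of a polydisc. By admissibility, $F^0E$ extends to a subbundle of the canonical extension of $E$, and has a holomorphic section $f_0$ lifting $1$ \cite{Ka}. The coordinates of $u=e-f_0\in V_\CC$ and of $\nabla u$ in a flat frame are moderate. The Hodge norms of flat vectors and of the Higgs field $\theta$ of $V$ are moderate as well \cite{Sc,CKS}.

The vector $w=u-b$ lies in $F^0V$. As $b$ is real, this gives $\|b\|\leq2\|u\|$ and $\|w\|\leq3\|u\|$. The component of $\partial w$ in $V^{-1,0}$ is $\theta(w^{0,-1})$. By \eqref{eq type},
$$\|\partial b\|\leq\|\nabla u\|+3\|\theta\|\,\|u\|,$$
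which is moderate.
\end{proof}

\section{Normal functions of maximal rank}

We now bound the height from below when the Betti form is positive at some point. It is not enough to know that the bundle $L$ of Theorem~\ref{thm BP} is big, because its degree on a curve also counts the singularities of the metric at the boundary. We need a section that vanishes enough to absorb them. Multiplier ideals are used to control such singularities in \cite{BBHJ} and \cite{Do}.

\begin{proposition}\label{prop big}
Let $\nu$, $\bar S$ and $D$ be as in Theorem~\ref{thm BP}, and let $A$ be an ample line bundle on $\bar S$. Suppose that $n=\dim S\geq1$ and that $\beta_\nu$ is positive definite at a point $x_0\in S$. Then there are $c>0$ and a dense open $U\subset S$ such that
$$h(y^*\nu)\geq c\deg\bar y^*A$$
for every curve $y:Y\to U$, where $\bar y:\bar Y\to\bar S$ is the extension to the smooth completion.
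\end{proposition}
\begin{proof}
Write the metric of $L$ locally as $e^{-\phi}$, and let $\cI(m\phi)$ be the ideal of germs $s$ for which $|s|^2e^{-2m\phi}$ is locally integrable. Fix $k$ such that Lemma~\ref{lem growth} holds along all of $D$, and put $N=nk$.

\emph{Step 1. A local section $s$ of $\cI(m\phi)$ satisfies $|s|e^{-m\phi}=O(|\sigma|^{-N})$ on $S$.} The implied constant may depend on $s$ and $m$, but $N$ does not.

For $x\in S$ near $D$, take the ball $B$ with center $x$ and radius $r=\varepsilon|\sigma(x)|^k$. Here $\varepsilon$ is fixed, and so small that $|\sigma|\geq|\sigma(x)|/2$ on $B$. By Lemma~\ref{lem growth} there is $C_0$, independent of $x$, such that $C_0|z-x|^2/r^2-\phi(z)$ is plurisubharmonic on $B$. Hence so is
$$|s(z)|^2\exp\big(2mC_0|z-x|^2/r^2-2m\phi(z)\big).$$
The mean value inequality gives
$$|s(x)|^2e^{-2m\phi(x)}\leq\frac{e^{2mC_0}}{\mathrm{vol}(B)}\int_B|s|^2e^{-2m\phi}=O(r^{-2n}),$$
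as claimed.

\emph{Step 2. For large $m$, the sheaf $\cO(mL-A-ND)\otimes\cI(m\phi)$ has a non-zero section.}

Take coordinates $z$ centered at $x_0$. Let $\rho$ be a cut-off function, equal to $1$ near $x_0$ and supported where $\beta_\nu>0$. For small $\alpha>0$, the weight $\phi'=\phi+\alpha\rho\log|z|$ is still plurisubharmonic. Put $M_m=K_{\bar S}+A+mL$. Nadel's theorem \cite{De} gives
$$H^1(\bar S,\cO(M_m)\otimes\cI(m\phi'))=0.$$
The quotient $\cI(m\phi)/\cI(m\phi')$ is supported at $x_0$, and its length is asymptotic to $(m\alpha)^n/n!$. Therefore $h^0(\cO(M_m)\otimes\cI(m\phi))$ grows at least like a positive multiple of $m^n$.

Choose a smooth very ample divisor $R$ such that $R-(K_{\bar S}+2A+ND)$ is linearly equivalent to an effective divisor $R'$. Take $R$ very general in its linear system, so that it contains no associated point of any of the countably many sheaves $\cO/\cI(m\phi)$. Since $h^0(R,M_m|_R)=O(m^{n-1})$, for large $m$ some non-zero section of $\cO(M_m)\otimes\cI(m\phi)$ vanishes on $R$. Its quotient by the equation of $R$ still lies in $\cI(m\phi)$, by the choice of $R$. Multiplying by the equation of $R'$ gives the required section.

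\emph{Step 3.} Multiply this section by the $N$-th power of the equation of $D$. We obtain a non-zero section $t$ of $mL-A$, and by Step 1 the function $|t|e^{-m\phi}$ is bounded on $S$ near each point of $D$. Let $U\subset S$ be the set where $t\neq0$, and let $y:Y\to U$ be a curve.

The pulled-back metric on $\bar y^*L$ is semipositive, and it is smooth on $Y$. Its curvature current is therefore $\kappa\,y^*\beta_\nu+\sum_pn_p\delta_p$, where $p$ runs over $\bar Y\setminus Y$ and $n_p\geq0$ is the Lelong number of $\phi\circ\bar y$ at $p$. The bound on $|t|e^{-m\phi}$ gives $\mathrm{ord}_p(\bar y^*t)\geq mn_p$. Hence
$$m\Big(\kappa\,h(y^*\nu)+\sum_pn_p\Big)-\deg\bar y^*A=\deg\mathrm{div}(\bar y^*t)\geq m\sum_pn_p .$$
The proposition follows with $c=1/(m\kappa)$.
\end{proof}

\section{Normal functions without abelian part}

In this section we show that the component of a normal function in its carrier is pulled back from one of maximal rank.

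We identify a fiber of $V$ with the group of automorphisms of the corresponding fiber of $E$ that act trivially on $V$ and on $E/V$. By the \emph{connected monodromy group} we mean the identity component of the Zariski closure of the monodromy. Andr\'e \cite[Theorem 1]{An} proved that at a Hodge generic point it is a normal subgroup of the Mumford--Tate group.

\begin{lemma}\label{lem unip}
Let $N$ be the connected monodromy group of $E$, and put $U=N\cap V$. Then $U$ is a subvariation of $V$, and $db$ takes its values in $U_\RR$.
\end{lemma}
\begin{proof}
The group $U$ is normalized by the monodromy and, by Andr\'e's theorem, by the generic Mumford--Tate group. So it is a subvariation.

After a finite \'etale cover we may assume that the monodromy lies in $N$. The group $N$ acts on $E/U$ through $N/U$. This is the connected monodromy group of the pure variation $V$, so it is reductive. Hence the invariants of $E/U$ surject onto $\QQ(0)$. By the theorem of the fixed part \cite{SZ}, they form a constant subvariation of mixed Hodge structure. That subvariation contains a real vector of $F^0$ lifting $1$. Such a vector is unique in $E/U$, so $e-b$ is constant modulo $U$.
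\end{proof}

We need the mixed Ax--Schanuel theorem in the following form.

\begin{theorem}[Chiu \cite{Ch}, Gao--Klingler \cite{GK}]\label{thm AS}
Let $E$ be an admissible graded-polarized variation on a smooth connected variety $T$, with connected monodromy group $N$. Let $\Phi$ be a local lift of its period map, with values in the $N(\CC)$-orbit $\check D$ of a Hodge filtration. Let $\Lambda$ be an irreducible analytic germ that is Zariski dense in $T$. Then the Zariski closure of the graph of $\Phi|_\Lambda$ in $T\times\check D$ has dimension at least $\dim\Lambda+\dim\check D$.
\end{theorem}

\begin{proposition}\label{prop leaves}
Suppose that $V=W(\nu)$. Then the maximal rank $r$ of $\beta_\nu$ equals the generic rank of the period map of $E$.
\end{proposition}
\begin{proof}
The Betti map factors through the period map, so the latter has rank at least $r$. The form $\beta_\nu$ has rank $r$ on an open set $S^\circ$ that is dense for the classical topology. On $S^\circ$ the level sets of $b$ are complex manifolds of codimension $r$. We will show that the period map is constant on the germ $\Lambda$ of the level set through each Hodge generic point $z\in S^\circ$. These points are dense, so this proves the proposition.

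Let $T$ be the smooth locus of the Zariski closure of $\Lambda$. Very general points of $\Lambda$ are Hodge generic in $S$, so after moving $z$ in $\Lambda$ we may assume that $z\in T$. Let $G$ be the Mumford--Tate group of $E_z$. Let $N$ be the connected monodromy group of $E|_T$, and put $U=N\cap V$.

\emph{First we show that $U=0$.} Let $\check D$ be the orbit in Theorem~\ref{thm AS}, and let $\check D_0$ be its image in the flag variety of $V_\CC$. The fiber of $\check D\to\check D_0$ through $\Phi(z)$ contains the $U(\CC)$-orbit $U_\CC/F^0U$. By homogeneity,
$$\dim\check D\geq\dim\check D_0+\tfrac12\dim_\QQ U.$$
The filtrations satisfying $e-b(z)\in F^0$ form an algebraic subset of $\check D$. This subset contains $\Phi(\Lambda)$ and maps injectively to $\check D_0$. So Theorem~\ref{thm AS} gives $\dim\Lambda+\dim\check D\leq\dim T+\dim\check D_0$, and therefore
$$2(\dim T-\dim\Lambda)\geq\dim_\QQ U .$$

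The kernel of $db$ on the tangent space of $T$ at $z$ is the tangent space of $\Lambda$. So the left side is the real rank of $db|_T$ at $z$. By Lemma~\ref{lem unip}, applied on $T$, the image of this map lies in $U_\RR$, and hence equals $U_\RR$. Now \eqref{eq type} shows that $U$ has only the Hodge types $(-1,0)$ and $(0,-1)$.

The space $U$ is stable under $G$, and $z$ is Hodge generic in $S$. Thus $U$ is the fiber of a subvariation over a finite \'etale cover of $S$. Since $V_\ab=0$, we get $U=0$.

\emph{Next we show that $N$ is trivial.} Let $M\subset G$ be the connected monodromy group of $E$ on $S$. By Lemma~\ref{lem unip} and the hypothesis $V=W(\nu)$, we have $M\cap V=V$. So $V$ and $N$ are normal subgroups of $G$ with trivial intersection, and they commute. This says that $N$ acts trivially on $V$. Then $N\subset V$, and so $N=U$ is trivial.

Thus $E|_T$ has finite monodromy. By the theorem of the fixed part, its period map is locally constant.
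\end{proof}

\section{The height gap on a stratum}

\begin{proposition}\label{prop stratum}
Let $\nu$ and $S$ be as in Theorem~\ref{thm general}, and let $Z\subset S$ be an irreducible closed subvariety. There are a dense open $U\subset Z$ and a constant $c>0$ such that the alternative of Theorem~\ref{thm general} holds for every curve whose generic point maps to $U$.
\end{proposition}
\begin{proof}
Removing finitely many points from a curve changes none of the quantities involved. We may therefore shrink $Z$ freely, and we assume that it is smooth.

Let $W=W(\nu|_Z)$, and let $\mu$ be the orthogonal projection of $\nu|_Z$ to $W$. Then $W(\mu)=W$, and $\beta_\nu\geq\beta_\mu$ on $Z$. The differential of the Betti map of $\nu|_Z$ takes its values in $(V|_Z)_\ab\oplus W$. For a curve $y:Y\to Z$, the pull-back of $(V|_Z)_\ab$ lies in $(y^*V)_\ab$. This has two consequences. First, $(y^*\nu)_\tr$ is flat if $y^*\mu$ is flat. Second, $W(y^*\nu)\subset y^*W$, so that $d(W(y^*\nu))\leq d(y^*W)$.

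It is therefore enough to show, after shrinking $Z$, that for every curve $y$ in $Z$ either $y^*\mu$ is flat or
\begin{equation}\label{eq goal}
h(y^*\mu)\geq c\,\big(1+d(y^*W)\big).
\end{equation}
We may replace $Z$ by a connected finite \'etale cover, of degree $q$ say. Indeed, every curve lifts to it after a cover of degree at most $q$, and this changes $c$ by a factor of at most $q$. So we may assume that the monodromy of the extension $E$ defined by $\mu$ lies in a neat arithmetic group $\Pi$. In particular, its local monodromy along the boundary of any subvariety is unipotent.

Let $\mathcal D$ be the mixed period domain. By Bakker, Brunebarbe and Tsimerman \cite{BBT}, the period map $Z\to\Pi\backslash\mathcal D$ is a dominant algebraic morphism $\pi:Z\to Z'$ followed by a closed analytic embedding. Since $\Pi$ acts freely on $\mathcal D$, the variation $E$ is pulled back from $Z'$. If $\pi\circ y$ is constant, then $y^*\mu$ is flat. So we assume that $\dim Z'\geq1$, and consider only curves for which $\pi\circ y$ is not constant.

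Shrink $Z'$ so that it is smooth and there is a smooth connected locally closed subvariety $Z_0\subset Z$ that is finite \'etale over $Z'$. Let $q_0$ be the degree of $Z_0\to Z'$. The form $\beta_\mu$ is pulled back from $Z'$, and by Proposition~\ref{prop leaves} its maximal rank is $\dim Z'$. Hence its restriction to $Z_0$ is positive definite somewhere.

Choose a smooth projective compactification $\bar Z_0$ with simple normal crossings boundary. Let $B$ be the canonical extension to $\bar Z_0$ of the Griffiths bundle of $W$. Choose an ample line bundle $A$ such that $A-B$ is also ample, and apply Proposition~\ref{prop big} to $\mu|_{Z_0}$. After shrinking $Z'$ again, and with it $Z$ and $Z_0$, we obtain $c_0>0$ such that every non-constant curve $y_0:Y_0\to Z_0$ satisfies
$$h(y_0^*\mu)\geq c_0\deg\bar y_0^*A\geq c_0\big(1+d(y_0^*W)\big).$$

Given $y:Y\to Z$, let $Y_0$ be a connected component of $Y\times_{Z'}Z_0$. It has some degree $q'\leq q_0$ over $Y$, and its projection $y_0$ to $Z_0$ is not constant. Since $E$ comes from $Z'$, the variation $y_0^*E$ is the pull-back of $y^*E$ to $Y_0$. Therefore
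$$q'h(y^*\mu)=h(y_0^*\mu)\geq c_0\big(1+q'd(y^*W)\big).$$
This gives \eqref{eq goal} with $c=c_0/q_0$.
\end{proof}

\end{document}
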